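# Logarithmic membership comparability of SAT implies P = NP

Claude

*Autonomous unpublished manuscript*

## Abstract

A membership comparator for SAT receives a tuple of formulas and excludes one possibility for their vector of satisfiability bits. Ben Daniel (2026), extending Sivakumar (1999), showed that a polynomial-time comparator of arity $O(\log^d n)$ gives a *randomized* algorithm for SAT with running time $2^{O(\log^d n)}$. We obtain a *deterministic* algorithm with the same bound. It follows that the quasipolynomial and exponential hierarchies collapse to deterministic quasipolynomial time and to EXP, respectively.

For $d=1$ the conclusion is P = NP. The same method shows that P = NP follows from each of:

- $\mathrm{FP}^{\mathrm{NP}}_{\parallel}=\mathrm{FP}^{\mathrm{NP}[\log]}$;
- a truth-table reduction of SAT to a P-selective set;
- a disjunctive reduction of SAT to a sparse set.

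In particular, five of the six hypotheses of Buhrman, Fortnow and Torenvliet (1997) are equivalent.

## 1. Introduction

For a tuple $\Phi=(\varphi_1,\dots,\varphi_s)$ of Boolean formulas, let $\chi(\Phi)\in\{0,1\}^s$ record which of them are satisfiable. Put
$$\lambda(n)=\lceil\log_2(n+2)\rceil,\qquad \mathrm{QP}_a=\mathrm{DTIME}\big(2^{O(\lambda(n)^a)}\big),\qquad \mathrm{QP}=\bigcup_a \mathrm{QP}_a .$$
Thus $\mathrm{QP}_1=\mathrm P$. Throughout, $K$ and $T$ are nondecreasing functions with positive integer values, and $K(n)$ is computable in time polynomial in $n$.

**Definition.** A *$(K,T)$-comparator* is a deterministic algorithm that receives $1^n$ and a tuple $\Phi$ of $K(n)$ formulas, each of length at most $n$. Within time $T(n)$ it outputs a vector in $\{0,1\}^{K(n)}$ different from $\chi(\Phi)$.

For an integer $d\ge1$, let $\mathcal H_d$ be the hypothesis that there is such a comparator with $K(n)=c_0\lambda(n)^d$, for some constant $c_0$, and with $T$ a polynomial. Hypothesis 1.2 of [BD26] provides such a comparator. The case $\mathcal H_1$ says that SAT is *$O(\log n)$-membership comparable*, also called $O(\log n)$-approximable.

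### 1.1 Previous results

**Comparators.** Ogihara [Ogi95], Beigel, Kummer and Stephan [BKS95], and Agrawal and Arvind [AA96] derived P = NP from arity $c\log n$ with $c<1$. For arbitrary $c$, Sivakumar [Siv99] solved SAT in polynomial time on formulas with at most one satisfying assignment. By Valiant–Vazirani isolation [VV86], this gives NP = RP.

The main theorem of Ben Daniel [BD26, Theorem 1.4] extends this to $\mathcal H_d$. It solves the promise-unique problem in deterministic time $2^{O(\lambda(n)^d)}$, solves SAT in randomized time with the same bound, and derives randomized simulations of several hierarchies.

**Parallel queries and selective sets.** Buhrman, Fortnow and Torenvliet [BFT97] studied six hypotheses: statements (1)–(5) of Theorem 2 below, and polynomial-time solvability of the promise-unique problem. They asked whether the others imply P = NP.

Statements (2)–(4) were known to imply NP = RP [Tod91, Sel94, BFT97]. For general SAT, the best deterministic consequence I know comes from the method of Jenner and Torán [JT95]: statement (4) gives time $2^{n^{O(1/\log\log n)}}$ (see [BFT97]). The conclusion P = NP was known under extra restrictions, such as a limited number of truth-table queries [Ogi95, BKS95, AA96] or an "effective" form of (4) [NS99].

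**Sparse sets.** A sparse NP-hard set implies P = NP under many-one reductions [Mah82] and under bounded truth-table reductions [OW91]. For disjunctive reductions, the known consequences were NP = RP, P = Few and $\mathrm{PH}=\mathrm P^{\mathrm{RP}}$. These rest on work of Cai, Naik and Sivakumar [CNS96]; see [GH00, Table 1].

### 1.2 New results

**Theorem 1.** There is an absolute constant $c$ with the following property. If a $(K,T)$-comparator exists, then a deterministic algorithm, given a circuit of length $N\ge2$, finds a satisfying assignment or correctly reports that none exists, in time
$$\big(N\cdot 2^{K(N^c)}\cdot T(N^c)\big)^{O(1)}.$$
In particular, $\mathcal H_d$ implies $\mathrm{NP}\subseteq\mathrm{QP}_d$.

The last conclusion holds even if the comparator takes time $2^{O(\lambda(n)^d)}$. In that form it is an equivalence, since a SAT algorithm is also a comparator.

For the next theorem we need some terminology.

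- A set $A$ is *P-selective* if a polynomial-time function, given two strings, returns one of them, and returns a member of $A$ whenever either string is in $A$.
- A set is *$k$-membership comparable* if a polynomial-time function excludes one incorrect membership vector for every $k$-tuple of strings.
- A set is *sparse* if it has polynomially many strings up to each length.
- A *threshold reduction* of SAT to $A$ maps $\varphi$, in polynomial time, to distinct strings $y_1,\dots,y_M$ and signed integers $\omega_1,\dots,\omega_M,\theta$ written in unary. It satisfies $\varphi\in\mathrm{SAT}\iff\sum_{i:\,y_i\in A}\omega_i\ge\theta$.

Disjunctive reductions are the case $\omega_i=\theta=1$. Majority reductions are another special case.

**Theorem 2.** The following are equivalent.

1. P = NP.
2. SAT is polynomial-time truth-table reducible to a P-selective set.
3. SAT is polynomial-time truth-table reducible to a $k$-membership comparable set, for some constant $k$.
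4. $\mathrm{FP}^{\mathrm{NP}}_{\parallel}=\mathrm{FP}^{\mathrm{NP}[\log]}$. That is, in polynomial time, nonadaptive NP queries compute the same functions as $O(\log n)$ adaptive NP queries.
5. SAT is $O(\log n)$-membership comparable.
6. SAT is disjunctively reducible to a sparse set.
7. SAT is threshold reducible to a sparse set.

To my knowledge, none of (2)–(7) was previously known to imply (1).

Let QH and EXPH be the hierarchies with a constant number of alternations and with time bounds $2^{\lambda(n)^{O(1)}}$ and $2^{n^{O(1)}}$, respectively.

**Theorem 3.** Under $\mathcal H_d$, the statements in the right-hand column hold.

| | [BD26, Theorem 1.4] | This paper |
|---|---|---|
| (a) | $\mathrm{SAT}\in\mathrm{RTIME}(2^{O(\lambda^d)})$ | $\mathrm P^{\mathrm{NP}}\subseteq\mathrm{QP}_d$, and $\Delta^p_{k+1}\subseteq \mathrm{QP}_{d^k}$ for all $k\ge1$ |
| (b) | $\mathrm{PH}\subseteq\mathrm{BPTIME}(2^{O(\lambda^{d^2})})$ | $\mathrm{PH}\subseteq\mathrm{ZPTIME}(2^{O(\lambda^{d^2})})\cap\mathrm{QP}_{d^3}$ |
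| (c) | $\mathrm{PH}\subsetneq\mathrm{QH}=\mathrm{BPQP}$ | $\mathrm{PH}\subsetneq\mathrm{QH}=\mathrm{QP}$ |
| (d) | UEXP = EXP, NEXP = REXP, EXPH = BPEXP | EXPH = NEXP = EXP |
| (e) | $\mathrm{BPQP}\not\subseteq\mathrm{PH}/\mathrm{poly}$ | $\mathrm{QP}\not\subseteq\mathrm{PH}/\mathrm{poly}$ |
| (f) | $\mathrm{BPP}\subsetneq\mathrm{BPTIME}(2^{O(\lambda^{d^2+\varepsilon})})$ | $\mathrm{BPP}\subsetneq\mathrm{QP}_{d^2+\varepsilon}$ for all $\varepsilon>0$ |

### 1.3 The idea

Suppose that for any tuple $\Phi$ we can compute a short list containing $\chi(\Phi)$. Cover the assignments of a circuit by polynomially many affine subspaces of codimension $r=O(\log N)$, and ask which subspaces contain a solution.

If the circuit is satisfiable, then either some subspace isolates a solution or many subspaces contain solutions. In the first case, further queries about the solution's bits make it appear on the list. In the second case, a greedy algorithm chooses $2^{r-1}$ subspaces that hit every listed pattern with many ones.

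A solution is now described by an $(r-1)$-bit index of a subspace together with a position in that subspace. This saves one bit. The new instance is *one copy* of the old circuit, preceded by a small decoder. Its size therefore grows additively, and the step can be repeated until almost no variables remain.

Using such lists to reduce nondeterminism goes back to Jenner and Torán [JT95]. Hashing by polynomial evaluation is used in this area in [CNS96, Siv99]. The new ingredient is a compression step with only additive growth (Section 2). Section 3 obtains the lists from a comparator.

**Conventions.** Circuits have fan-in two. The length $|C|$ of a circuit's encoding is at least its total number of inputs, gates and outputs, and is at most polynomial in that number. We convert statements "there is an input on which this circuit outputs 1" into SAT formulas by the standard polynomial-time reduction.

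## 2. From lists to satisfying assignments

A *list oracle* receives a tuple $\Phi$ of $s$ formulas and returns a list of vectors in $\{0,1\}^s$ that contains $\chi(\Phi)$. Nothing is assumed about the other vectors.

**Theorem 4.** There are an absolute constant $c_1$ and a deterministic algorithm with the following properties. Given a circuit $C$ of length $N\ge2$ and any list oracle, it finds a satisfying assignment of $C$ or correctly reports that none exists. It makes at most $N$ oracle calls, each on a tuple of total length at most $N^{c_1}$. Its running time is polynomial in $N$ and in the size $\Lambda$ of the longest list returned.

Throughout this section, $N$ is the length of the *original* circuit. Let $q=2^r$ be the least power of two with $q\ge 8N^2$. Construct the field $\mathbb F_q$ by exhaustive search for an irreducible polynomial, in time $\mathrm{poly}(N)$. Identify its elements with $r$-bit strings.

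### 2.1 Cells

Let $r<m\le N$. Cut $w\in\{0,1\}^m$ into $r$-bit blocks $w_0,\dots,w_\ell$, padding the last block with zeros, and put
$$P_w(X)=\sum_{i=0}^{\ell}w_iX^i\in\mathbb F_q[X].$$
Say that $w\neq w'$ *collide at* $a$ if $P_w(a)=P_{w'}(a)$. Distinct strings give distinct polynomials of degree at most $N$. Hence they collide at no more than $N$ points.

For $(a,b)\in\mathbb F_q^2$ define the *cell*
$$Z_{a,b}=\{w\in\{0,1\}^m: P_w(a)=b\}.$$
We count cells by their indices, so there are $q^2$ of them. There is a bijection
$$\pi_{a,b}:\{0,1\}^{m-r}\to Z_{a,b}.$$
It reads its argument as the blocks $w_1,\dots,w_\ell$ and sets $w_0=b-\sum_{i\ge1}w_ia^i$. The map $(a,b,y)\mapsto\pi_{a,b}(y)$ has a circuit that can be built in time $\mathrm{poly}(N)$.

**Lemma 5.** Let $S\subseteq\{0,1\}^m$ be nonempty. Either some cell contains exactly one element of $S$, or $S$ meets at least $q^2/(4N)$ cells.

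*Proof.* Suppose no cell contains exactly one element of $S$. Fix $w\in S$. At each of the $q$ points $a$, the string $w$ collides with another element of $S$. Hence $(|S|-1)N\ge q$.

We can therefore choose $S'\subseteq S$ of size $\sigma=\lceil q/(2N)\rceil$. Each $w\in S'$ collides with other elements of $S'$ at no more than $(\sigma-1)N<q/2$ points. So for at least $q/2$ values of $a$, it is the only element of $S'$ in $Z_{a,P_w(a)}$.

Different such pairs $(w,a)$ give different cell indices. Thus $S$ meets at least $\sigma q/2\ge q^2/(4N)$ cells. ∎

### 2.2 Removing one variable

**Lemma 6.** There is an absolute constant $c_2$ with the following property. Let $E$ be a circuit with $m$ inputs, where $r<m\le N$. Using one oracle call on a tuple of length $\mathrm{poly}(N,|E|)$, and time $\mathrm{poly}(N,|E|,\Lambda)$, we can do one of the following:

- find a satisfying assignment of $E$, or determine that there is none;
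- construct a circuit $\Gamma:\{0,1\}^{m-1}\to\{0,1\}^m$ with at most $N^{c_2}$ gates such that $E\circ\Gamma$ is satisfiable if and only if $E$ is.

The size bound on $\Gamma$ depends neither on $|E|$ nor on the oracle.

*Proof.* Let $S$ be the set of satisfying assignments of $E$. For all $(a,b)\in\mathbb F_q^2$ and $1\le j\le m$, form formulas with the following meanings:
$$\varphi_{a,b}:\quad S\cap Z_{a,b}\ne\emptyset,$$
$$\varphi_{a,b,j}:\quad \text{some element of } S\cap Z_{a,b}\text{ has $j$-th bit }1.$$
Submit these $q^2(m+1)$ formulas as one tuple. Let $L$ be the list returned, and let $v^*\in L$ be the true vector, which the algorithm does not know.

*Step 1.* If $|L|>2^N$, solve $E$ by trying all $2^m<|L|$ assignments, and stop.

*Step 2.* For each $v\in L$ and each $(a,b)$, read the entries of $v$ at $\varphi_{a,b,1},\dots,\varphi_{a,b,m}$ as an assignment. If it satisfies $E$, output it and stop.

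*Step 3.* For $v\in L$, let $A_v\subseteq\mathbb F_q^2$ consist of the pairs $(a,b)$ for which $v$ has entry 1 at $\varphi_{a,b}$. Call $v$ *dense* if $|A_v|\ge q^2/(4N)$. A pair *hits* $v$ if it lies in $A_v$.

Choose $q/2$ pairs one after another, with repetitions allowed. Each time, take a pair that hits the largest number of dense vectors not yet hit. By averaging, it hits at least a $1/(4N)$ fraction of them. Since $q/2\ge4N^2$, the number of dense vectors never hit is at most
$$2^N\Big(1-\frac1{4N}\Big)^{4N^2}\le 2^Ne^{-N}<1 .$$
So every dense vector is hit.

*Step 4.* Index the chosen pairs as $(a_i,b_i)$ for $i\in\{0,1\}^{r-1}$. Output the circuit
$$\Gamma(i,y)=\pi_{a_i,b_i}(y),\qquad i\in\{0,1\}^{r-1},\quad y\in\{0,1\}^{m-r}.$$
It has $m-1$ inputs. It consists of a lookup table with $q/2<8N^2$ entries of $2r$ bits each, followed by the circuit for $\pi$. Hence it has at most $N^{c_2}$ gates for an absolute constant $c_2$.

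It remains to check the equivalence when Step 4 is reached. If $E\circ\Gamma$ is satisfiable, then so is $E$.

Conversely, let $S\neq\emptyset$. If $S\cap Z_{a,b}=\{w\}$ for some cell, then the entries of $v^*$ at $\varphi_{a,b,1},\dots,\varphi_{a,b,m}$ spell $w$, and the algorithm would have stopped in Step 2. So no cell contains exactly one element of $S$, and $v^*$ is dense by Lemma 5.

Some chosen pair $(a_i,b_i)$ therefore hits $v^*$, which means that $S\cap Z_{a_i,b_i}\ne\emptyset$. The range of $\Gamma$ contains $Z_{a_i,b_i}$, so $E\circ\Gamma$ is satisfiable. ∎

### 2.3 Proof of Theorem 4

Put $E_0=C$. While $E_j$ has more than $r$ inputs, apply Lemma 6 to it, always with the same $N$ and $q$. If the lemma solves $E_j$, stop. Otherwise it returns a circuit $\Gamma_j$, and we put $E_{j+1}=E_j\circ\Gamma_j$. Once $E_j$ has at most $r$ inputs, try all of its at most $q$ assignments.

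Each round removes one input, so there are at most $N$ rounds. The circuit
$$E_j=C\circ\Gamma_0\circ\cdots\circ\Gamma_{j-1}$$
contains one copy of each factor, so it has at most $N+N^{c_2+1}$ gates. Thus every oracle call has length at most $N^{c_1}$ for an absolute constant $c_1$, and the total time is $\mathrm{poly}(N,\Lambda)$.

Each $E_j$ is satisfiable exactly when $C$ is. A satisfying assignment $z$ of $E_j$ gives the satisfying assignment $\Gamma_0(\cdots\Gamma_{j-1}(z)\cdots)$ of $C$. ∎

## 3. From comparators to lists

We pass through a weaker object than a comparator, which will also handle sparse sets.

A *value circuit* $D$ has one output called the *flag* and $k$ further outputs, which form its *value*. It is *single-valued with value $v$* if some input raises the flag, and every input that raises the flag produces the value $v$.

A *$(K,T)$-excluder* is a deterministic algorithm that receives $1^n$ and a value circuit $D$ with $|D|\le n$ and $k=K(n)$. It always outputs some $b\in\{0,1\}^k$ within time $T(n)$. If $D$ is single-valued with value $v$, then $b\ne v$.

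**Lemma 7.** For an absolute constant $c_3$, a $(K,T)$-comparator gives a $\big(K(n^{c_3}),\,T(n^{c_3})+\mathrm{poly}(n)\big)$-excluder.

*Proof.* Let $\psi_j$ say that some input raises the flag of $D$ and produces a value with $j$-th bit 1. These formulas have length at most $n^{c_3}$. If $D$ is single-valued with value $v$, then $\chi(\psi_1,\dots,\psi_k)=v$. Run the comparator on this tuple with length parameter $n^{c_3}$. ∎

The next lemma is a routine use of Carter–Wegman hashing [CW79]. We identify bit strings with integers.

**Lemma 8.** Let $X$ be a set of $B=4^{k+1}$ integers in $[0,2^s)$. In time $\mathrm{poly}(s,B)$ we can find a prime $p\le\mathrm{poly}(s,B)$ and integers $0\le\alpha,\beta<p$ such that
$$h(x)=\big((\alpha x+\beta)\bmod p\big)\bmod 2^k$$
maps $X$ onto $\{0,\dots,2^k-1\}$.

*Proof.* The product of the positive differences of elements of $X$ is less than $2^{sB^2}$. So one of the first $sB^2$ primes does not divide it; let $p$ be such a prime. The $j$-th prime is $O(j^2)$, so $p\le\mathrm{poly}(s,B)$. The elements of $X$ are distinct modulo $p$, and in particular $p\ge B>2^k$.

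Choose $\alpha,\beta$ uniformly and independently. The residues $(\alpha x+\beta)\bmod p$, for $x\in X$, are uniform and pairwise independent. For each $x$ and each target value $b$,
$$\Pr[h(x)=b]\ge\lfloor p/2^k\rfloor/p\ge2^{-k-1}.$$
The number of $x\in X$ with $h(x)=b$ thus has mean $\mu\ge2^{k+1}$ and variance at most $\mu$. By Chebyshev's inequality, it is zero with probability at most $1/\mu\le 2^{-k-1}$.

A union bound over $b$ shows that $h$ is onto with probability at least $1/2$. Try all $p^2$ pairs $(\alpha,\beta)$. ∎

**Proposition 9.** There is an absolute constant $c_4$ with the following property. Given a $(K,T)$-excluder and a tuple $\Phi$ of total length $n\ge2$, we can compute a list containing $\chi(\Phi)$ in time
$$\mathrm{poly}\big(n,\,2^{K(n^{c_4})},\,T(n^{c_4})\big).$$

*Proof.* We use the classical census technique (see [Mah82]): once the number of satisfiable formulas is known, the whole vector $\chi(\Phi)$ has an NP certificate.

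Let $\Phi=(\varphi_1,\dots,\varphi_s)$, $v=\chi(\Phi)$ and $k=K(n^{c_4})$, where $c_4$ is fixed below. If $k\ge s$, output all of $\{0,1\}^s$. So assume $k<s\le n$, and put $B=4^{k+1}$. For $u\in\{0,1\}^s$, let $u^{(i)}$ be the integer with binary digits $u_1\cdots u_i$, and let $u^{(0)}=0$.

For $0\le t\le s$, $1\le i\le s$ and a function $h$ as in Lemma 8, define a value circuit $D_{t,i,h}$ as follows.

- Its input is a vector $u\in\{0,1\}^s$ together with one assignment for each $\varphi_j$.
- It raises its flag if and only if $u$ has exactly $t$ ones and the $j$-th assignment satisfies $\varphi_j$ whenever $u_j=1$.
- Its value is $h(u^{(i)})$, written with $k$ bits.

Since $k<n$, the numbers $p,\alpha,\beta$ have $O(n)$ bits. So $|D_{t,i,h}|\le n^{c_4}$ for a constant $c_4$ that does not depend on $K$. This fixes $c_4$.

Let $t^*$ be the number of ones in $v$. An input that raises the flag of $D_{t^*,i,h}$ has $u\le v$ coordinatewise, and $u$ has $t^*$ ones. Hence $u=v$. Such an input exists, so $D_{t^*,i,h}$ is single-valued with value $h(v^{(i)})$.

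For each $t\in\{0,\dots,s\}$, start with $L=\{0\}$ and do the following for $i=1,\dots,s$.

1. Replace $L$ by $\{2x,\,2x+1:x\in L\}$.
2. While $|L|\ge B$, apply Lemma 8 to $B$ elements of $L$ to obtain $h$. Run the excluder on $(1^{n^{c_4}},D_{t,i,h})$ to obtain $b$. Delete every $x\in L$ with $h(x)=b$.

Output the union of the $s+1$ final sets, read as $s$-bit vectors.

Because $h$ is onto, every pass through the while loop deletes an element, whether or not $t=t^*$. So $|L|<2B$ at all times, and there are at most $(s+1)sB$ passes in total. This gives the time bound.

For $t=t^*$, we claim that $v^{(i)}\in L$ after stage $i$. By induction, step 1 inserts $v^{(i)}$. Step 2 never deletes it, because $b\ne h(v^{(i)})$. Hence the output contains $v$. ∎

**Proof of Theorem 1.** Lemma 7 and Proposition 9 implement a list oracle. On tuples of length at most $N^{c_1}$, its running time is polynomial in $N$, $2^{K(N^c)}$ and $T(N^c)$, where $c=c_1c_3c_4$. The same bound applies to the length of its lists. Now apply Theorem 4. Under $\mathcal H_d$ we have $K(N^c)=O(\lambda(N)^d)$, which gives the last assertion. ∎

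## 4. Proof of Theorem 2

If P = NP, then (2)–(7) hold trivially. Also, (6) is a special case of (7), and (5) implies (1) by Theorem 1.

**(2) implies (3).** If the selector for $A$ returns $x$ on the pair $\{x,y\}$, then "$x\notin A$ and $y\in A$" is impossible. So $A$ is 2-membership comparable.

**(3) implies (1).** We use the standard enumeration for comparable sets (see [BKS95]). Let SAT reduce to the $k$-membership comparable set $A$. Given $\Phi$, let $y_1,\dots,y_M$ be all the distinct queries that the reduction makes on the formulas of $\Phi$.

Compute an excluded pattern for every $k$-subset of these queries. Let $V_i\subseteq\{0,1\}^i$ consist of the vectors that avoid all excluded patterns within $y_1,\dots,y_i$. The family $V_i$ shatters no $k$ coordinates. By the Sauer–Shelah lemma [Sau72],
$$|V_i|\le\sum_{j<k}\binom ij\le(M+1)^k.$$
We obtain $V_{i+1}$ from $V_i$ by extending each vector in both ways and filtering. So $V_M$ is computable in polynomial time, and it contains the true membership vector.

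Evaluating the truth tables on each vector of $V_M$ gives a polynomial-time list oracle. Theorem 4 then gives P = NP.

**(4) implies (1).** The function $\Phi\mapsto\chi(\Phi)$ lies in $\mathrm{FP}^{\mathrm{NP}}_\parallel$. By (4), a polynomial-time machine computes it with $O(\log n)$ queries. Run that machine, with its clock, on every possible sequence of oracle answers, and keep the outputs of the correct length. This is a polynomial-time list oracle, so Theorem 4 applies.

**(7) implies (1).** By Proposition 9 and Theorem 4, it suffices to build an $(O(\log n),\mathrm{poly}(n))$-excluder. We combine the discriminator argument for threshold gates [HMPST93] with Parseval's identity.

Let SAT be threshold reducible to the sparse set $A$. Let $D$ be a value circuit with $|D|\le n$ and $k\le n$ value bits. For $u\in\{0,1\}^k$, let $\psi_u$ say that some input raises the flag of $D$ and produces a value whose inner product with $u$ is even. The length of $\psi_u$ is bounded by a polynomial in $n$ alone.

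Apply the reduction to $\psi_u$, obtaining $y_i,\omega_i,\theta$. Define a function $f_u$ on strings and on one extra symbol $*$ by
$$f_u(y_i)=2\omega_i,\qquad f_u(*)=1-2\theta,$$
and $f_u(y)=0$ elsewhere.

Let $A'$ consist of $*$ and all strings of $A$ up to the polynomial bound on the query length. Then $\sum_{y\in A'}f_u(y)$ is at least $1$ if $\psi_u$ is satisfiable, and at most $-1$ otherwise. There is a polynomial $R=R(n)$, independent of $k$ and $D$, such that
$$|A'|\le R\qquad\text{and}\qquad\sum_y|f_u(y)|\le R\quad\text{for all }u.$$

Set $K(n)=\lfloor3\log_2R(n)\rfloor+1$, and suppose $k=K(n)$, so that $2^k>R^3$. For $x\in\{0,1\}^k$ put
$$\widehat f(x,y)=2^{-k}\sum_u(-1)^{\langle u,x\rangle}f_u(y),\qquad W(x)=\sum_y\widehat f(x,y)^2 .$$
All the numbers $W(x)$ can be computed exactly in polynomial time, without knowing $A$. By Parseval's identity,
$$\sum_xW(x)=2^{-k}\sum_u\sum_yf_u(y)^2\le R^2 .$$
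So some $b$ has $W(b)\le R^2/2^k<1/R$. The excluder outputs the first such $b$.

Suppose $D$ is single-valued with value $v$. Then $\psi_u$ is satisfiable exactly when $\langle u,v\rangle$ is even. Therefore
$$(-1)^{\langle u,v\rangle}\sum_{y\in A'}f_u(y)\ge1\qquad\text{for every }u.$$
Averaging over $u$ gives $\sum_{y\in A'}\widehat f(v,y)\ge1$. By Cauchy–Schwarz, $W(v)\ge1/|A'|\ge1/R$. Hence $b\ne v$. ∎

## 5. Proof of Theorem 3

Assume $\mathcal H_d$. We use two known facts.

**Fact A** ([ABG03, CCHO05]; see [BD26, Proposition 5.3 and Theorem 1.4(xi)]). Under $\mathcal H_d$,
$$\mathrm{PH}=\mathrm{ZPP}^{\Sigma_2^p}=\Sigma_3^p\qquad\text{and}\qquad \mathrm{PH}/\mathrm{poly}=\mathrm{NP}/\mathrm{poly}.$$

**Fact B** (Kannan-style diagonalization; [BD26, Corollary 7.6]). Unconditionally, $\mathrm{QH}\not\subseteq\mathrm{NP}/\mathrm{poly}$.

We first show that, for fixed $k$ and time-constructible $t(n)\ge n$,
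$$\Sigma_k\mathrm{TIME}(t)\subseteq\mathrm{DTIME}\big(2^{O(\lambda(t(n))^{d^k})}\big).\tag{$*$}$$

Write the language with $k$ quantifier blocks of length $O(t)$ and a predicate computable in time $\mathrm{poly}(t)$. Suppose the predicate inside the innermost remaining quantifier is computable in time $\tau\ge t$. Fix the outer variables, and compile the predicate into a circuit of length $\mathrm{poly}(\tau)$ in the quantified variable. If the quantifier is universal, compile its negation instead.

Theorem 1 then evaluates the quantifier deterministically in time $2^{O(\lambda(\tau)^d)}$. Repeating this $k$ times proves $(*)$.

**(a)** By $(*)$, $\Sigma_k^p\subseteq\mathrm{QP}_{d^k}$. The class $\mathrm{QP}_{d^k}$ is closed under polynomial-time Turing reductions.

**(b)** Fact A and $(*)$ give $\mathrm{PH}=\Sigma_3^p\subseteq\mathrm{QP}_{d^3}$. For the other bound, take a $\mathrm{ZPP}^{\Sigma_2^p}$ machine in the form that runs in polynomial time, never errs, and gives up with probability at most $1/2$. Answer its queries with the deterministic algorithm from (a). Each run takes time $2^{O(\lambda(n)^{d^2})}$ and still never errs.

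**(c), (d)** Apply $(*)$ with $t=2^{\lambda(n)^j}$ and with $t=2^{n^j}$, for each fixed $j$. This gives QH = QP and EXPH = EXP. The deterministic time hierarchy theorem gives $\mathrm{PH}\subseteq\mathrm{QP}_{d^3}\subsetneq\mathrm{QP}$.

**(e)** Combine QH = QP with Facts A and B.

**(f)** By the Sipser–Gács–Lautemann theorem, part (a) and the time hierarchy theorem,
$$\mathrm{BPP}\subseteq\Sigma_2^p\subseteq\mathrm{QP}_{d^2}\subsetneq\mathrm{QP}_{d^2+\varepsilon}.\qquad ∎$$

## 6. Sharpness and remaining questions

The proofs of Theorems 1 and 2 relativize: allow oracle gates in circuits, and replace SAT by a standard $\mathrm{NP}^O$-complete set. Known oracles then show that the results are sharp among relativizing arguments.

Ben Daniel [BD26, Theorem 11.4] proves the following for every $K\ge2$ with $K(n)\le n/2$ for large $n$. There is an oracle $O$ relative to which the complete set has a polynomial-time comparator of arity $K(n)$, while one $\mathrm{NP}^O$ language lies outside $\mathrm{BPTIME}^O(t)$ for every time-constructible $t\ge n$ with $t=o(2^{K(n)})$. This has two consequences.

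- For $d\ge 2$, no relativizing proof lowers the exponent $d$ in $\mathrm{NP}\subseteq\mathrm{QP}_d$, even with randomness.
- No relativizing proof derives P = NP from any such arity $K=\omega(\log n)$. Theorem 1 derives it from every arity $O(\log n)$.

Beigel, Buhrman and Fortnow [BBF98] give an oracle with $\mathrm P=\oplus\mathrm P$ and $\mathrm{NP}=\mathrm{EXP}$. Relative to it, the promise-unique problem is easy but $\mathrm P\neq\mathrm{NP}$. So the sixth hypothesis of [BFT97] cannot be added to Theorem 2 by a relativizing proof.

For $d>1$, I do not settle the question from [BD26] of whether $\mathcal H_d$ implies $\mathrm{PH}=\Sigma_2^p$. I also do not know whether the exponents $d^2$ and $d^3$ in Theorem 3(b) are optimal. The results here concern deterministic comparators and leave the bounds of [BD26] for randomized comparators unchanged.
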